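\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\wt}{\widetilde}
\newcommand{\one}{\mathbf 1}
\newcommand{\bbc}{\mathbb C}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Extremality of the Fisher-Hartwig exponents]
{Occupation numbers of impenetrable bosons and Toeplitz determinants with
arbitrary symbols: extremality of the Fisher-Hartwig exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound all the occupation numbers of $N$ impenetrable bosons in one dimension in an
arbitrary free-fermion state. For every choice of orbitals, the $k$-th occupation number
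is at most $C\sqrt{N/k}\,\ln^2(k+1)$, with an absolute constant $C$. Apart from the logarithm,
this is the law that Fisher-Hartwig asymptotics give for the homogeneous ground state.
Thus no external potential, excitation, temperature, or time evolution improves its exponents.
We deduce that, for every measurable symbol with $|f|\le1$, the product of Toeplitz determinants
$D_n(f)D_n(zf)$ decays in mean square at least at the Fisher-Hartwig rate $n^{-1/2}$, up to logarithms.
The proofs rest on the exact solution of an extremal problem for minors of a contraction.
\end{abstract}

\maketitle

\section{Introduction}

Let $\psi_1,\dots,\psi_N$ be orthonormal functions on $\mathbb R$ or on $\mathbb Z$, and put
\begin{equation}\label{Psi}
\Psi(x_1,\dots,x_N)=\frac1{\sqrt{N!}}\prod_{i<j}\operatorname{sgn}(x_j-x_i)\;
\det\big(\psi_i(x_j)\big)_{i,j=1}^N .
\end{equation}
Our subject is the spectrum of the one-particle density matrix
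\begin{equation}\label{rho}
\rho(x,y)=N\int\overline{\Psi(x,x_2,\dots,x_N)}\,\Psi(y,x_2,\dots,x_N)\,dx_2\cdots dx_N ,
\end{equation}
where integrals are sums in the case of $\mathbb Z$. Its eigenvalues
$\lambda_1\ge\lambda_2\ge\cdots$ are called occupation numbers. They add up to $N$, and
Bose-Einstein condensation means that $\lambda_1$ is of order $N$.

As Girardeau \cite{Gir} observed, the eigenfunctions of impenetrable bosons in an external potential
can be taken in the form (\ref{Psi}). The time evolution preserves this form,
even if the potential depends on time. On $\mathbb Z$ the same holds for hard-core bosons with
nearest-neighbor hopping, that is, for the $XX$ spin chain \cite{LSM}.
An interval or a circle is included by extending the $\psi_i$ by zero.

Without the signs in (\ref{Psi}), all nonzero occupation numbers would equal $1$.
With the signs, even the simplest case leads to Toeplitz determinants
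\[
D_n(f)=\det(f_{j-k})_{j,k=0}^{n-1},\qquad
f_j=\frac1{2\pi}\int_0^{2\pi}f(e^{i\theta})e^{-ij\theta}d\theta,
\]
with singular symbols. This case is the ground state on a circle with no potential.
In \cite{Sch}, Schultz showed that the homogeneous gas does not condense. In \cite{L}, Lenard expressed
$\rho$ as a Toeplitz determinant and estimated it by an inequality due to Szeg\H o.
In \cite{W}, Widom established the asymptotics of such determinants.

\begin{theorem}[Lenard and Szeg\H o \cite{L}, Widom \cite{W}]\label{known}
For the ground state on a circle of length $2\pi$, one has $2\pi\rho(x,y)=R_N(x-y)$,
where $R_N(t)=D_{N-1}(|z-1||z-e^{it}|)$. For $0<t<2\pi$,
\[
R_N(t)\le\left(\frac{eN}{\sin(t/2)}\right)^{1/2},\qquad
\lim_{N\to\infty}\frac{R_N(t)}{\sqrt N}=\frac{G(3/2)^4}{(2\sin(t/2))^{1/2}},
\]
where $G$ is Barnes' function.
\end{theorem}

Here the occupation numbers are the Fourier coefficients of $R_N$. By dominated convergence,
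there is a constant $c>0$ such that, for this state,
\begin{equation}\label{ring}
\liminf_{N\to\infty}\frac{\lambda_k}{\sqrt N}\ge\frac c{\sqrt k},\qquad k=1,2,\dots
\end{equation}

Lenard's problem and the Ising model were the two sources of the Fisher-Hartwig conjecture
\cite{FH,L2}; see \cite{DIK2} for the history. After work of many authors (see \cite{Ehr}),
the general form of the conjecture, due to Basor and Tracy \cite{BT}, was proved by
Deift, Its, and Krasovsky \cite{DIK}. In \cite{CK}, Claeys and Krasovsky treated merging
singularities and proved Dyson's formula for $\lambda_1$ on the circle.
For recent asymptotic results on homogeneous states, see \cite{GKMW}.

The square-root law has been found far outside the reach of these theorems.
In \cite{FFGW}, Forrester, Frankel, Garoni, and Witte derived it for the harmonic trap.
In \cite{BD}, Brun and Dubail predicted the density matrix in a general smooth trap by field theory.
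In \cite{RM1,RM2}, Rigol and Muramatsu observed the law numerically in lattice traps,
and then far from equilibrium, in a gas released from a product state (see also \cite{V,T}).
On the rigorous side, Seiringer and Warzel \cite{SW} excluded condensation in random potentials
whose eigenfunctions are localized.

These results suggest that the Fisher-Hartwig exponents do not depend on the Toeplitz structure
or on the Hamiltonian, and that they are a constraint on {\it all} states of the form (\ref{Psi}).
Our main result is that this is so. Here and below, $C$ denotes various absolute constants.
In Section \ref{sec-high}, we prove

\begin{theorem}\label{main}
For every $N$, every orthonormal system $\psi_1,\dots,\psi_N$, and every $k\ge1$,
\begin{equation}\label{mainbound}
\lambda_1+\cdots+\lambda_k\le C\sqrt{Nk}\,\ln^2(k+1).
\end{equation}
For $k=1$ one has explicitly $\lambda_1\le100\sqrt N$. Consequently,
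\begin{equation}\label{Schatten}
\lambda_k\le C\sqrt{\frac Nk}\,\ln^2(k+1),\qquad
\tr\rho^p\le C_p\,N^{p/2}\quad\text{for every }p>2,
\end{equation}
where $C_p$ depends only on $p$.
The same bounds hold for the restriction $\rho_I=\one_I\rho\one_I$ to any interval $I$,
with $N$ replaced by $N_I=\tr\rho_I$. They also hold for any statistical mixture of the states
(\ref{Psi}), with $N$ replaced by the mean number of particles.
\end{theorem}

\begin{remark}
By (\ref{ring}), the powers of $N$ and of $k$ in (\ref{mainbound}) are optimal. So is the range $p>2$
in (\ref{Schatten}), since $N^{-1}\tr\rho^2\to\infty$ on the circle.
We do not know whether the factor $\ln^2(k+1)$ can be removed.
\end{remark}

\begin{remark}
The theorem covers excited states, canonical and grand canonical Gibbs states, generalized Gibbs ensembles,
and their evolution under arbitrary time-dependent potentials, uniformly in time.
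It does not cover bosons with finite repulsion, whose states are not of the form (\ref{Psi}).
\end{remark}

Our second task is to return to Toeplitz determinants. The central step in \cite{DIK} is the comparison of
$D_n(f)$ with $D_n(z^\ell f)$ for Fisher-Hartwig symbols. For a general symbol with $|f|\le1$,
the Cauchy-Binet formula gives $|D_n(f)|^2+|D_n(zf)|^2\le1$, which implies no decay.
In Section \ref{sec-Toep}, we prove

\begin{theorem}\label{Toep}
Let $f$ be any measurable function on the unit circle with $|f|\le1$. Then
\begin{equation}\label{T1}
\sum_{n=1}^L|D_n(f)D_n(zf)|^2\le C\ln^5(L+1),\qquad L\ge1 .
\end{equation}
If, in addition, $f$ is real-valued, then
\begin{equation}\label{T2}
\sum_{n=1}^L|D_n(zf)|^2\le C\ln^5(L+1),\qquad L\ge1,
\end{equation}
and $1+f_0,\,D_1(zf),\,D_2(zf),\dots$ are the Fourier coefficients of a positive measure $\sigma$
such that $\sigma(I)\le C|I|^{1/2}$ for every arc $I$.
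\end{theorem}

In particular, $|D_n(f)D_n(zf)|\le n^{-1/2}\ln^3n$ for a set of $n$ of density one.
We do not prove such a bound for every individual $n$.

\begin{example}
Let $f(e^{i\theta})=e^{-i(\theta-\pi)/2}$, $0<\theta<2\pi$, the symbol of the critical Ising model.
Both $|D_n(f)|$ and $|D_n(zf)|$ are asymptotic to $G(1/2)G(3/2)n^{-1/4}$ (see \cite[Theorem 1.1]{DIK}).
Next let $f(e^{i\theta})=\operatorname{sgn}\sin\theta$, a constant multiple of the symbol of Basor and Tracy \cite{BT}.
Then $zf$ has two jumps with parameters $\beta=1/2$, and $|D_n(zf)|$ is of order $n^{-1/2}$.
Thus the sums (\ref{T1}) and (\ref{T2}) can grow like $\ln L$.
No symbol bounded by $1$, however irregular, has a slower power of mean-square decay than these Fisher-Hartwig symbols.
\end{example}

The exponent in both theorems comes from an extremal problem that can be solved exactly.
We write $[a,b]$ for an interval of integers and $A_{R,S}$ for the submatrix of $A$ with rows $R$ and columns $S$.
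A contraction is a matrix of operator norm at most $1$.
Let $m$ be a positive even integer, and fix integers $1\le x_1<\dots<x_m\le L$.
For a matrix $A$ with rows and columns indexed by $[0,L]$, set
\begin{equation}\label{Delta}
\Delta_j(A)=\begin{cases}
\det A_{[0,x_j-1],[1,x_j]},& j\text{ odd},\\
\det A_{[1,x_j],[0,x_j-1]},& j\text{ even}.
\end{cases}
\end{equation}
For a decreasing list of real numbers, define
\[
E(t_0,\dots,t_m)=\frac12\sum_{a<b}(-1)^{b-a+1}(t_a-t_b)\ln(t_a-t_b),
\]
with $E=0$ for a list of one number. In Section \ref{sec-ext}, we prove

\begin{theorem}\label{ext}
For any $t_0>t_1>\dots>t_m$,
\begin{equation}\label{exact}
\max_{\|A\|\le1}\ \prod_{j=1}^m|\Delta_j(A)|^{t_{j-1}-t_j}
=\exp\big\{E(t_0,\dots,t_m)+E(t_1,\dots,t_{m-1})\big\}.
\end{equation}
In particular, for every contraction $A$,
\begin{equation}\label{gm}
\Big(\prod_{j=1}^m|\Delta_j(A)|\Big)^{1/m}\le m^{-1/4}.
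\end{equation}
\end{theorem}

\begin{remark}
The proof shows that a unitary maximizer is built from two Cauchy matrices. For equally spaced $t_j$ these are,
up to diagonal factors and one extra row or column, sections of $\big(1/(j-k+\frac12)\big)$.
This is a Toeplitz matrix with a single Fisher-Hartwig jump, $|\beta|=1/2$.
So the singularity appears as the solution of a variational problem over all contractions.
\end{remark}

The passage from Theorem \ref{ext} to Theorem \ref{main} has three steps.
The minors (\ref{Delta}) represent the matrix elements of the Bose field between two nested Slater determinants.
First, a winding argument in the plane turns (\ref{gm}) into an $L^2$ bound on these matrix elements that depends only on $N$.
Second, fixing the particles outside an interval reduces an off-diagonal block of $\rho$ to such matrix elements.
Third, an anticommutation argument shows that many orthogonal modes cannot all be large together. This gives the dependence on $k$.

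Several ingredients are standard. The formula for $\rho$ in terms of minors goes back to \cite{LSM,Sch}, and
adjugate matrices are used for $\rho$ in \cite{SW}. That Slater determinants remain Slater determinants when occupation
variables are fixed is well known (see, e.g., \cite{TD}). The Cauchy form of the eigenvectors of a bordered
diagonal matrix is classical. No asymptotic theorem for determinants is used in the proofs.

We close with an application to the Ising model. We obtain (\ref{T1}) from the following
inequality, valid for every $L\times L$ contraction $T$:
\begin{equation}\label{orderdisorder}
\sum_{I}\big|\det T_{I,I}\,\det T_{I,I+1}\big|^2\le CL\ln^5(L+1),
\end{equation}
where $I$ runs over the nonempty intervals in $[1,L-1]$. For a transverse-field Ising chain with arbitrary couplings
and fields, at any temperature, these two minors are, up to sign, the disorder and the order correlation functions
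(cf.\ \cite{LSM}). Levin \cite{Lev} showed that order and disorder cannot coexist in a gapped chain.
Inequality (\ref{orderdisorder}) gives the sharp power for free fermions with no assumption of a gap.
In mean square and up to logarithms, the product of the two correlations decays at least as fast as at the homogeneous critical point.

\section{Slater determinants and hard-core bosons. Determinantal identities}\label{sec-pre}

Until Section \ref{sec-line} we work on a finite chain $[1,L]$. Inner products are linear in the second argument,
$e_x$ are the coordinate vectors, $\one_J$ is the coordinate projection onto a set $J$, and $\|\cdot\|_2$ is the Hilbert-Schmidt norm.
For a Hermitian matrix $B$, let $S_k(B)$ be the maximum of $\tr\Pi B$ over orthogonal projections $\Pi$ of rank at most $k$.
It is convex and subadditive in $B$. For $B\ge0$ it is the sum of the $k$ largest eigenvalues.

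The Fock space consists of the functions $\Phi(S)$ of a subset $S\subset[1,L]$. Define
\[
(b_x\Phi)(S)=\Phi(S\cup\{x\}),\qquad
(c_x\Phi)(S)=(-1)^{\#\{s\in S:\,s<x\}}\Phi(S\cup\{x\})
\]
for $x\notin S$, and let both expressions vanish for $x\in S$. The $b_x$ are the hard-core Bose operators and the
$c_x$ are the Fermi operators. From the definitions,
\begin{equation}\label{comm}
c_s\text{ and }c_s^*\text{ commute with $b_x$ if $s<x$, and anticommute with $b_x$ if $s>x$.}
\end{equation}
Put $b(\varphi)=\sum\varphi(x)b_x$, $c^*(h)=\sum h(x)c_x^*$, and $c(h)=c^*(h)^*$.
We identify the Fock space with the exterior algebra of $\bbc^L$, so that $c^*(h)\Phi=h\wedge\Phi$.

A {\it Slater vector} is a unit vector $\Psi=\psi_1\wedge\dots\wedge\psi_N$. We write $W$ for the span of the $\psi_i$
and $P$ for the orthogonal projection onto $W$. For $S=\{s_1<\dots<s_N\}$ we have $\Psi(S)=\det(\psi_i(s_j))$, so
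(\ref{rho}) becomes
\[
\rho(x,y)=\langle b_x\Psi,b_y\Psi\rangle,\qquad
\langle\varphi',\rho\varphi\rangle=\langle b(\varphi')\Psi,b(\varphi)\Psi\rangle .
\]
Note that $\rho(x,x)=P_{xx}\le1$.

We recall some standard facts. The vector $c(h)\Psi=c(Ph)\Psi$ is $\|Ph\|$ times a Slater vector whose space is a hyperplane in $W$.
Likewise, $c^*(h)\Psi=c^*((1-P)h)\Psi$ is $\|(1-P)h\|$ times a Slater vector whose space contains $W$ as a hyperplane.
If $\Gamma(B)$ denotes the action of a matrix $B$ on the exterior algebra, then
\begin{gather}
\langle\Psi,\Gamma(B)\Psi\rangle=\det(PB|_W)=\det(1+(B-1)P),\label{G1}\\
\Gamma(B+t\,he_y^*)=\Gamma(B)+t\,c^*(h)\Gamma(B)c_y .\label{G2}
\end{gather}
Finally, if $Y$ is Hermitian and $\mathcal Y=\sum Y_{st}c_s^*c_t$, then
\begin{equation}\label{var}
\|(\mathcal Y-\tr YP)\Psi\|=\|(1-P)YP\|_2\le\|Y\|_2 .
\end{equation}

\begin{lemma}[Density matrix and minors]\label{minors}
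Let $A$ be an $L\times L$ Hermitian contraction. There is a mixture of Slater vectors whose density matrix satisfies
\[
2\rho(x,x)=1+A_{xx},\qquad 2\rho(x,y)=\det A_{[x+1,y],[x,y-1]}\quad(x<y).
\]
\end{lemma}

\begin{proof}
Let $K=(1+A)/2$. Form $W$ by including each vector of an orthonormal eigenbasis of $K$ independently, with probability equal to its eigenvalue.
The last determinant in (\ref{G1}) is affine in each of these choices, so its mean is $\det(1+(B-1)K)$.
The mean of $P_{xx}$ is $K_{xx}$, which gives the first formula.

For $x<y$ we have $b_x^*b_y=c_x^*\Gamma(1-2\cdot\one_{[x+1,y-1]})c_y$. By (\ref{G2}), $\rho(x,y)$ is the coefficient of $t$ in
\[
\det\big(1-2\cdot\one_{[x+1,y-1]}K+t\,e_xe_y^*K\big).
\]
The rows outside $[x,y-1]$ are rows of the identity. The coefficient is therefore the determinant, on the columns $[x,y-1]$,
of row $y$ of $A/2$ followed by rows $x+1,\dots,y-1$ of $-A$. Moving the first row to the bottom cancels the signs.
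\end{proof}

For an interval $J\subset[1,L]$ and a set $\omega$ disjoint from $J$, let
\[
\Phi^\omega(S)=\Phi(S\cup\omega),\qquad S\subset J .
\]
This is a vector in the Fock space of the chain $J$, and
$\langle\Phi',\Phi\rangle=\sum_\omega\langle\Phi'^{\,\omega},\Phi^\omega\rangle$.
In general $b(\varphi')\Psi$ is not a multiple of a Slater vector. The next lemma shows that it becomes one once $\omega$ is fixed.

\begin{lemma}[Fixing the particles outside an interval]\label{cond}
Let $\Psi$ be a Slater vector with $N$ particles, and suppose that $\Psi^\omega\ne0$. Then $\Psi^\omega$ is a multiple of a Slater vector
with $N-|\omega|$ particles. If $\varphi'$ vanishes on $J$, then
$(b(\varphi')\Psi)^\omega=c(h)\Psi^\omega$ for some $h\in\bbc^J$.
\end{lemma}

\begin{proof}
Let $u_s=(\psi_i(s))_{i=1}^N\in\bbc^N$. Since $\Psi^\omega\neq0$, the vectors $u_t$, $t\in\omega$, are independent.
The quotient $V$ of $\bbc^N$ by their span is spanned by the images of the $u_s$, $s\in J$.
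No point of $\omega$ lies between two points of $J$. Hence there is a volume form $D$ on $V$ such that
\[
\Psi^\omega(\{s_1<\dots<s_q\})=D(u_{s_1},\dots,u_{s_q}),\qquad q=N-|\omega| .
\]
This proves the first assertion. If $q=0$, the second holds with $h=0$.

Let $q\ge1$ and $S=\{s_1<\dots<s_{q-1}\}\subset J$. A point $y\notin J\cup\omega$ lies on one side of all of $S$. Therefore
$\Psi(S\cup\omega\cup\{y\})=\pm D(u_y,u_{s_1},\dots,u_{s_{q-1}})$, with a sign that does not depend on $S$.
Summing over $y$ gives
\[
(b(\varphi')\Psi)^\omega(S)=D(u,u_{s_1},\dots,u_{s_{q-1}})
\]
for some $u\in V$ independent of $S$. On the other hand, $(c_s\Psi^\omega)(S)=D(u_s,u_{s_1},\dots,u_{s_{q-1}})$ for $s\in J$.
It remains to write $u=\sum_{s\in J}\overline{h(s)}\,u_s$ in $V$.
\end{proof}

With a Slater vector $\Psi$ we associate the linear operator $F$ on $\bbc^L$ given by
\begin{equation}\label{F}
(Fh)(x)=\langle c(h)\Psi,b_x\Psi\rangle .
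\end{equation}
Clearly $F=FP$ and $|(Fh)(x)|\le\|h\|$. Assume $N\ge1$, and fix a unit vector $v\in W$. For $x\in[0,L]$ define
\[
M_x=P(1-2\cdot\one_{[1,x]})|_W,\qquad w_x=\adj(M_x)v,\qquad
p_x=\det M_x,\qquad q_x=\langle v,w_x\rangle ,
\]
where $\adj$ is the adjugate. The $M_x$ are Hermitian operators on $W$ that decrease from $M_0=1$ to $M_L=-1$.
The numbers $p_x,q_x$ are real, and $w_x\in W\subset\bbc^L$.

\begin{lemma}\label{ident}
For $1\le x\le L$,
\begin{equation}\label{Fw}
(Fv)(x)=w_{x-1}(x)=w_x(x).
\end{equation}
For $0\le x<y\le L$,
\begin{equation}\label{wedge}
p_xq_y-p_yq_x=2\langle w_y,\one_{[x+1,y]}w_x\rangle .
\end{equation}
Moreover, there is a Hermitian unitary matrix $A$, indexed by $[0,L]$, such that
\begin{equation}\label{Fminor}
|(Fv)(x)|=|\det A_{[0,x-1],[1,x]}|=|\det A_{[1,x],[0,x-1]}|,\qquad 1\le x\le L.
\end{equation}
\end{lemma}

\begin{proof}
We have $b_x=\Gamma(1-2\cdot\one_{[1,x-1]})c_x$. Let $u=Pe_x$. By (\ref{G1}) and (\ref{G2}), $(Fv)(x)$ is the coefficient of $t$
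in $\det(M_{x-1}+tvu^*)$, which is $u^*\adj(M_{x-1})v=w_{x-1}(x)$. Since $M_x=M_{x-1}-2uu^*$, we also have
$u^*\adj(M_x)=u^*\adj(M_{x-1})$. This proves (\ref{Fw}).

Formula (\ref{wedge}) follows from
\[
p_x\adj(M_y)-p_y\adj(M_x)=\adj(M_y)(M_x-M_y)\adj(M_x).
\]

For the last assertion, let
\[
A=\begin{pmatrix}0&v^*\\ v&1-2P+vv^*\end{pmatrix}.
\]
This matrix interchanges $e_0$ and $v$, equals $-1$ on $W\ominus v$, and equals $1$ on $\bbc^L\ominus W$.
So it is Hermitian and unitary, and the two minors in (\ref{Fminor}) are complex conjugates.
In the first one, we remove the term $vv^*$ by subtracting multiples of row $0$.
What remains is, up to sign, the coefficient of $t$ in
\[
\det\big(1+(-2\cdot\one_{[1,x-1]}+t\,e_xv^*)P\big)=\det(M_{x-1}+tuv^*).
\]
This coefficient is $\overline{w_{x-1}(x)}$.
\end{proof}

\section{The extremal problem. Proof of Theorem \ref{ext}}\label{sec-ext}

Both sides of (\ref{exact}) depend only on the differences of the $t_j$, so we assume $t_m=0$.
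Put $\tau_j=t_{j-1}-t_j>0$ and $\varepsilon_a=(-1)^a$. Let $R_j$ and $C_j$ be the sets of rows and columns of $\Delta_j$.

\subsection{Conditions at a maximum}
The maximum in (\ref{exact}) exists by compactness, and it is positive because the $\Delta_j$ are nonzero polynomials.
It is attained at a unitary matrix. Indeed, write a maximizer as $U\operatorname{diag}(s_0,\dots,s_L)V$ with $U,V$ unitary.
The function $\sum\tau_j\ln|\Delta_j|$ is subharmonic in each $s_i$, so the $s_i$ can be moved to the unit circle one at a time without decreasing it.

Fix a unitary maximizer $A$. Let $Q_j$ be the matrix that equals $(A_{R_j,C_j})^{-1}$ in the block $C_j\times R_j$ and vanishes elsewhere.
Then $d\ln\Delta_j=\tr(Q_j\,dA)$. Set
\[
H=\sum_j\tau_jAQ_j,\qquad \wt H=\sum_j\tau_jQ_jA=A^{-1}HA .
\]
If $Z+Z^*\le0$, then $e^{sZ}A$ is a contraction for $s\ge0$. Differentiating at $s=0$ gives $\Re\tr(ZH)\le0$.
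Taking $Z$ skew-Hermitian, and then $Z=-uu^*$, we conclude that
\begin{equation}\label{pos}
H=H^*\ge0,\qquad \wt H=\wt H^*\ge0 .
\end{equation}

The columns of $AQ_j$ outside $R_j$ vanish, and its $R_j\times R_j$ block is the identity.
If $1\le a\le b$ and $b\in R_j$, then $a\in R_j$. Hence $H_{ab}=\delta_{ab}\sum_{j:\,b\in R_j}\tau_j$ for $1\le a\le b$.
The same argument applies to $\wt H$ with rows and columns interchanged. By (\ref{pos}), therefore,
\begin{equation}\label{arrow}
H=\begin{pmatrix}\alpha&u^*\\ u&X\end{pmatrix},\qquad
\wt H=\begin{pmatrix}\wt\alpha&\wt u^*\\ \wt u&\wt X\end{pmatrix},\qquad
\alpha=\sum_{j\ \mathrm{odd}}\tau_j=\sum_{j=0}^m\varepsilon_jt_j,
\end{equation}
where $X$ and $\wt X$ are diagonal.

To describe their entries, let $R_j'=R_j\setminus\{0\}$ and $C_j'=C_j\setminus\{0\}$. Put
$R_0'=C_0'=\emptyset$ and $R'_{m+1}=C'_{m+1}=[1,L]$. Both sequences of sets are nondecreasing, and
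\[
X_{bb}=t_j\ \text{ for }b\in R'_{j+1}\setminus R'_j,\qquad
\wt X_{bb}=t_j\ \text{ for }b\in C'_{j+1}\setminus C'_j,\qquad 0\le j\le m.
\]
The difference $|C_j'|-|R_j'|$ equals $-\varepsilon_j$ for $1\le j\le m$, and it vanishes for $j=0$ and $j=m+1$. Consequently,
\begin{equation}\label{ratio}
\frac{\det(z-\wt X)}{\det(z-X)}=\frac{\nu(z)}{\wt\nu(z)},\qquad
\nu(z)=\prod_{j=0}^m(z-t_j)^{\varepsilon_j},\qquad
\wt\nu(z)=\prod_{j=1}^{m-1}(z-t_j)^{-\varepsilon_j}.
\end{equation}

\subsection{The spectral data}
Define
\[
\mu(z)=\frac{\det(z-H)}{\det(z-X)}=z-\alpha-\sum_{b=1}^L\frac{|u_b|^2}{z-X_{bb}},
\]
and define $\wt\mu$ in the same way from $\wt H$. We claim that
\begin{equation}\label{munu}
\mu=\nu,\qquad\wt\mu=\wt\nu .
\end{equation}

Since $H$ and $\wt H$ are similar, (\ref{ratio}) gives $\mu/\wt\mu=\nu/\wt\nu$. Let $r=\mu/\nu=\wt\mu/\wt\nu$.
This rational function can have poles only at the points $t_j$.
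The functions $\mu$ and $\wt\mu$ have simple poles. Their real zeros are also simple, since their derivatives are at least $1$ on the real line.

At $t_j$ with $0<j<m$, the quotient $\mu/\wt\mu$ has order $2\varepsilon_j$. This forces $\mu$ to have order $\varepsilon_j$ there,
so $r$ is regular at $t_j$.
At $t_m=0$ the function $\wt\mu$ has no pole, because $\wt H\ge0$ implies $\wt u_b=0$ whenever $\wt X_{bb}=0$.
So $r$ is regular there too.
Thus $r$ has at most one pole, a simple one at $t_0$.
By the formula for $\alpha$ in (\ref{arrow}), both $\mu$ and $\nu$ equal $z-\alpha+O(1/z)$ at infinity.
Hence $r=1+O(z^{-2})$, which leaves only $r\equiv1$. This proves (\ref{munu}).

\subsection{Evaluation of the minors}
Let $e=e_0$ and $\wt e=Ae_0$. By (\ref{munu}),
\[
\langle e,(z-H)^{-1}e\rangle=1/\nu(z),\qquad
\langle\wt e,(z-H)^{-1}\wt e\,\rangle=1/\wt\nu(z).
\]
Let $\mathcal K$ and $\wt{\mathcal K}$ be the cyclic subspaces of $H$ generated by $e$ and $\wt e$.
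The spectrum of $H$ is $\{t_0,t_2,\dots,t_m\}$ on $\mathcal K$ and $\{t_1,t_3,\dots,t_{m-1}\}$ on $\wt{\mathcal K}$.
Therefore $\mathcal K\perp\wt{\mathcal K}$.

For subspaces $\mathcal U,\mathcal V$ of equal dimension, let $\cos(\mathcal U,\mathcal V)$ be the modulus of the determinant of the
inner products between their orthonormal bases. Then $|\Delta_j|=\cos(\mathcal R_j,\mathcal C_j)$, where
\[
\mathcal R_j=\operatorname{span}\{e_b:b\in R_j\},\qquad \mathcal C_j=\operatorname{span}\{Ae_b:b\in C_j\}.
\]
Let $\mathcal S_j$ be the spectral subspace of $H$ for the eigenvalues greater than $t_j$.
The space $\mathcal R_j$ is the corresponding spectral subspace of $X$, with $e$ added when $j$ is odd.
Now $X$ is the compression of $H$ to $e^\perp$, and it coincides with $H$ on $\mathcal K^\perp$.
The same reasoning applies to $\mathcal C_j$ and $\wt e$, with $\wt e$ added when $j$ is even. Hence
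\[
\mathcal R_j=(\mathcal R_j\cap\mathcal K)\oplus(\mathcal S_j\cap\mathcal K^\perp),\qquad
\mathcal C_j=(\mathcal C_j\cap\wt{\mathcal K})\oplus(\mathcal S_j\cap\wt{\mathcal K}^\perp).
\]
Both spaces split along $\mathcal K$, $\wt{\mathcal K}$, and $(\mathcal K\oplus\wt{\mathcal K})^\perp$, and they agree on the last of these. So
\begin{equation}\label{factor}
|\Delta_j|=\cos(\mathcal R_j\cap\mathcal K,\mathcal S_j\cap\mathcal K)\,
\cos(\mathcal C_j\cap\wt{\mathcal K},\mathcal S_j\cap\wt{\mathcal K}).
\end{equation}
The spaces in the first factor have dimension $\lceil j/2\rceil$, and those in the second have dimension $\lfloor j/2\rfloor$.

We compute the first factor inside $\mathcal K$. Put
\[
\gamma_a=\prod_{0\le b\le m,\ b\ne a}|t_a-t_b|^{-\varepsilon_a\varepsilon_b}.
\]
For even $a$, the residue of $1/\nu$ at $t_a$ is $\gamma_a$. So $H$ has a unit eigenvector $\xi_a\in\mathcal K$ with eigenvalue $t_a$ and
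$\langle\xi_a,e\rangle=\sqrt{\gamma_a}$.
For odd $b$, the vector $(H|_{\mathcal K}-t_b)^{-1}e$ is orthogonal to $e$ because $1/\nu(t_b)=0$.
It is thus an eigenvector of $X$ with eigenvalue $t_b$, and its squared norm is $-(1/\nu)'(t_b)=1/\gamma_b$.
Its normalization $\eta_b$ satisfies
\[
\langle\xi_a,\eta_b\rangle=\frac{\sqrt{\gamma_a\gamma_b}}{t_a-t_b}.
\]
The $\xi_a$ with $a<j$ form a basis of $\mathcal S_j\cap\mathcal K$. The $\eta_b$ with $b<j$, together with $e$ for odd $j$,
form a basis of $\mathcal R_j\cap\mathcal K$. We apply Cauchy's determinant formula, with one node at infinity for odd $j$. It gives
\[
\cos(\mathcal R_j\cap\mathcal K,\mathcal S_j\cap\mathcal K)
=\prod_{a<j}\gamma_a^{1/2}\prod_{a<b<j}(t_a-t_b)^{\varepsilon_a\varepsilon_b}
=\prod_{0\le a<j\le b\le m}(t_a-t_b)^{-\varepsilon_a\varepsilon_b/2}.
\]
The same computation with $\wt\nu$ shows that the second factor in (\ref{factor}) is this product restricted to $1\le a<j\le b\le m-1$.
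Since $\sum_{a<j\le b}\tau_j=t_a-t_b$, we obtain (\ref{exact}).

\subsection{Equal weights}
Let $m=2k$ and $t_j=m-j$. Put $g(d)=d\ln d$, with $g(0)=0$. The right-hand side of (\ref{exact}) is then $\kappa_k\kappa_{k-1}$, where
$\kappa_0=1$ and
\[
\ln\kappa_k=\frac12\sum_{d=1}^{2k}(-1)^{d+1}(2k+1-d)\,g(d).
\]
Subtracting, we find
\[
\ln\frac{\kappa_k}{\kappa_{k-1}}=-\frac12\sum_{i=1}^k\big[g(2i)-2g(2i-1)+g(2i-2)\big].
\]
The first bracket equals $2\ln2$. Since $g''(d)=1/d$ is convex, each of the others is at least
$\frac1{2i-1}\ge\frac12\ln\frac{2i+1}{2i-1}$. Thus
\[
\Big(\frac{\kappa_k}{\kappa_{k-1}}\Big)^4\le\frac3{16(2k+1)}\le\frac1{10k},\qquad
(\kappa_k\kappa_{k-1})^{-4}\ge10^{2k-1}k!\,(k-1)!\ge(2k)^{2k}.
\]
The last inequality holds for $k=1$. When $k$ increases by $1$, its left side is multiplied by $100k(k+1)$
and its right side by at most $4e^2(k+1)^2$, which is smaller.
Hence $\kappa_k\kappa_{k-1}\le m^{-m/4}$, which is (\ref{gm}).\qed

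\section{The largest occupation number}\label{sec-top}

\subsection{The norm of $F$}
We keep the notation of Lemma \ref{ident}.

\begin{lemma}\label{blocks}
Let $J_i=[x_i+1,y_i]$, $i=1,\dots,m$, be disjoint nonempty intervals, where $m$ may now be any positive integer. Put
\[
a_i=\max\big(\|\one_{J_i}w_{x_i}\|,\|\one_{J_i}w_{y_i}\|\big).
\]
Then $\sum a_i^2\le2\sqrt m$. In particular, the sum of $|(Fv)(x)|^2$ over any $m$ sites is at most $2\sqrt m$.
\end{lemma}

\begin{proof}
Let $U$ be a unitary matrix that preserves each $\bbc^{J_i}$ and fixes the remaining coordinate vectors.
It commutes with $\one_{[1,x]}$ when $x$ is one of the $x_i$ or $y_i$. Replacing $(P,v)$ by $(UPU^*,Uv)$ therefore replaces $w_x$ by $Uw_x$ for these $x$.

If $a_i=\|\one_{J_i}w_{x_i}\|$, let $U$ take $\one_{J_i}w_{x_i}$ to a multiple of $e_{x_i+1}$.
Otherwise, let it take $\one_{J_i}w_{y_i}$ to a multiple of $e_{y_i}$.
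By (\ref{Fw}), the $a_i$ are then the values of $|Fv|$, for the new Slater vector, at $m$ distinct sites.

Arrange these values as $a_1^*\ge a_2^*\ge\cdots$, so that $a_1^*\le1$. Apply (\ref{Fminor}) and (\ref{gm}) to the $2j$ sites
with the largest values. This gives $a^*_{2j}\le(2j)^{-1/4}$. For $m\ge2$ it follows that
\[
\sum a_i^2\le1+2\sum_{1\le j\le m/2}(2j)^{-1/2}\le1+\sqrt2\,\big(2\sqrt{m/2}-1\big)\le2\sqrt m .
\]
The case $m=1$ is trivial. The last assertion is the case of one-point intervals.
\end{proof}

Lemma \ref{blocks} gives $\|F\|^2\le2\sqrt L$. We now replace the number of sites by the number of particles.

\begin{proposition}\label{onepoint}
For every Slater vector with $N$ particles, $\|F\|^2\le14\sqrt N$.
\end{proposition}

\begin{proof}
Let $N\ge1$. Each $p_x$ is a real-analytic function of $P$ on the Grassmannian, and it equals $\pm1$ at the coordinate projections.
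By continuity we may therefore assume that no $p_x$ vanishes.
Consider the points $Z_x=(p_x,q_x)\in\mathbb R^2$, and write $Z_x\wedge Z_y=p_xq_y-p_yq_x$. By (\ref{Fw}) and (\ref{wedge}),
\begin{equation}\label{area}
Z_{x-1}\wedge Z_x=2|(Fv)(x)|^2\ge0 .
\end{equation}

The number of negative eigenvalues of $M_x$ is nondecreasing in $x$ and goes from $0$ to $N$. So it changes between $x-1$ and $x$ for at most $N$ sites $x$.
By Lemma \ref{blocks}, these sites contribute at most $2\sqrt N$ to $\|Fv\|^2$.

There are at most $N+1$ maximal intervals $[r,s]\subset[0,L]$ on which this number is constant. Consider one with $r<s$.
On it, $p_x$ has constant sign, and $q_x/p_x$ is nondecreasing by (\ref{area}).
Hence the triangles with vertices $0,Z_{x-1},Z_x$, $r<x\le s$, and their reflections in the origin have disjoint interiors.
Their total area is $2\sum_{r<x\le s}|(Fv)(x)|^2$.

Choose $r\le x'<y'\le s$ so that $\delta=|Z_{x'}\wedge Z_{y'}|$ is maximal. If $\delta=0$, the total area is zero.
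Otherwise, by Cramer's rule, every $Z_x$ with $x\in[r,s]$ lies in the parallelogram
$\{\alpha Z_{x'}+\beta Z_{y'}:|\alpha|,|\beta|\le1\}$, whose area is $4\delta$. In both cases, by (\ref{wedge}),
\[
\sum_{r<x\le s}|(Fv)(x)|^2\le2\delta\le4\max\big(\|\one_{[x'+1,y']}w_{x'}\|,\|\one_{[x'+1,y']}w_{y'}\|\big)^2 .
\]
The intervals $[x'+1,y']$ that come from different $[r,s]$ are disjoint. Lemma \ref{blocks} now gives
$\|Fv\|^2\le2\sqrt N+8\sqrt{N+1}\le14\sqrt N$.
\end{proof}

\subsection{From $F$ to the density matrix}

\begin{lemma}\label{corner}
Suppose that $k$ and $B$ are such that $S_k(F^*F)\le B\sqrt N$ for all Slater vectors on all finite chains.
Let $\rho$ be the density matrix of a Slater vector $\Psi$, and let $J,J'$ be disjoint intervals.
Then the sum of the $k$ largest singular values of $\one_{J'}\rho\one_J$ is at most
\[
\big(B\sqrt{N_J}\;S_k(\rho_{J'})\big)^{1/2}.
\]
\end{lemma}

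\begin{proof}
The sum equals $\sum_i\langle\chi_i,b(\varphi_i)\Psi\rangle$ with $\chi_i=b(\varphi_i')\Psi$, for some
orthonormal systems $\varphi_i\in\bbc^J$ and $\varphi_i'\in\bbc^{J'}$ of at most $k$ vectors each.
As $\varphi_i$ is supported in $J$,
\[
\langle\chi_i,b(\varphi_i)\Psi\rangle=\sum_\omega\langle\chi_i^\omega,b(\varphi_i)\Psi^\omega\rangle ,
\]
where $\omega$ runs over the subsets of the complement of $J$ with $\Psi^\omega\neq0$.

Let $F_\omega$ be the operator (\ref{F}) of the Slater vector $\Psi^\omega/\|\Psi^\omega\|$ on the chain $J$.
By Lemma \ref{cond}, $\chi_i^\omega=c(h)\Psi^\omega$. We may take $h$ in the space of that Slater vector, and then
$\|\chi_i^\omega\|=\|h\|\|\Psi^\omega\|$. Hence
\[
|\langle\chi_i^\omega,b(\varphi_i)\Psi^\omega\rangle|
=\|\Psi^\omega\|^2|\langle\overline{\varphi_i},F_\omega h\rangle|
\le\|\chi_i^\omega\|\,\|\Psi^\omega\|\,\|F_\omega^*\overline{\varphi_i}\| .
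\]
By the Cauchy-Schwarz inequality in $(i,\omega)$, the square of our sum is at most
\[
\sum_i\|\chi_i\|^2\cdot\sum_\omega\|\Psi^\omega\|^2S_k(F_\omega F_\omega^*)
\le S_k(\rho_{J'})\cdot B\sum_\omega\|\Psi^\omega\|^2\sqrt{N-|\omega|}.
\]
The numbers $\|\Psi^\omega\|^2$ form a probability distribution, under which $N-|\omega|$ has mean $N_J$.
Jensen's inequality completes the proof.
\end{proof}

Since $\rho(x,x)\le1$, every interval $I$ can be cut into two intervals $J,J'$, possibly empty, with
\begin{equation}\label{split}
N_J,\ N_{J'}\le\tfrac12(N_I+1).
\end{equation}

\begin{proposition}\label{top}
For every Slater vector and every interval $I$, $\|\rho_I\|\le100\sqrt{N_I}$.
\end{proposition}

\begin{proof}
We use induction on the length of $I$. If $N_I\le10^4$, the claim follows from $\|\rho_I\|\le N_I$.
Otherwise cut $I$ as in (\ref{split}). Both parts are then shorter than $I$. Put $n=(N_I+1)/2\le0.5001N_I$.
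By the induction hypothesis, Proposition \ref{onepoint}, and Lemma \ref{corner} with $k=1$,
\[
\|\rho_I\|\le\max(\|\rho_J\|,\|\rho_{J'}\|)+\|\one_{J'}\rho\one_J\|
\le\big(100+\sqrt{1400}\,\big)\sqrt n\le100\sqrt{N_I}.\qedhere
\]
\end{proof}

\section{Higher occupation numbers. Proof of Theorem \ref{main}}\label{sec-high}

\subsection{The singular values of $F$}
Along with $F$, consider the operator
\[
(\wt Fh)(x)=\langle\Psi,b_xc^*(h)\Psi\rangle .
\]
Since $FP=F$ and $\wt FP=0$, we have
\begin{equation}\label{FP}
F=(F-\wt F)P=(F+\wt F)P .
\end{equation}
By (\ref{comm}),
\begin{equation}\label{support}
\begin{aligned}
((F-\wt F)h)(x)&=0\quad\text{if $h$ is supported to the left of $x$},\\
((F+\wt F)h)(x)&=0\quad\text{if $h$ is supported to the right of $x$}.
\end{aligned}
\end{equation}
For a nonempty interval $J$, let $J^-$ and $J^+$ be the sets of sites to its left and to its right, and put
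\[
d_J=\|\one_{J^+}P\one_{J^-}\|_2^2 .
\]
This number measures the fermionic correlations that pass over $J$. When it is large, $F$ and $\wt F$ are small on $J$.

\begin{lemma}\label{damp}
For every nonempty interval $J$,
\[
\|\one_JF\|^2+\|\one_J\wt F\|^2\le\frac{C\sqrt{N_J+1}}{1+d_J}.
\]
\end{lemma}

\begin{proof}
Write $d=d_J$ and $n=N_J+1$. It suffices to prove that
\[
|\langle\Phi',b\,\Phi\rangle|\le Cn^{1/4}(1+d)^{-1/2},
\]
where $b=b(\varphi)$ for a unit vector $\varphi\in\bbc^J$, and $\Phi,\Phi'$ are Slater vectors whose projections $P_\Phi,P_{\Phi'}$
differ from $P$ by plus or minus a projection of rank at most one.
In these states the mean number of particles in $J$ is at most $n$. Also,
$bb^*-b^*b=\sum|\varphi(x)|^2(1-2b_x^*b_x)\le1$. So Proposition \ref{top} gives
\begin{equation}\label{bnorm}
\|b\,\Phi\|+\|b^*\Phi'\|\le Cn^{1/4}.
\end{equation}
This settles the case $d\le1$.

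Let $d>1$, and set
\[
Y=\one_{J^+}P\one_{J^-}+\one_{J^-}P\one_{J^+},\qquad \mathcal Y=\sum Y_{st}c_s^*c_t .
\]
Then $\|Y\|\le1$ and $\tr YP=\|Y\|_2^2=2d$. Hence the numbers $a=\tr YP_\Phi$ and $a'=\tr YP_{\Phi'}$ are at least $2d-1\ge d$.
By (\ref{comm}), $\mathcal Y$ anticommutes with $b$. Therefore
\[
(a+a')\langle\Phi',b\,\Phi\rangle
=-\langle(\mathcal Y-a')\Phi',b\,\Phi\rangle-\langle b^*\Phi',(\mathcal Y-a)\Phi\rangle .
\]
By (\ref{var}) and (\ref{bnorm}), the right-hand side is at most $Cn^{1/4}\sqrt d$ in modulus. Dividing by $a+a'\ge2d$ gives the claim.
\end{proof}

\begin{proposition}\label{KF}
There is an absolute constant $C_0$ such that $S_k(F^*F)\le C_0\sqrt{Nk}$ for every Slater vector and every $k\ge1$.
\end{proposition}

\begin{proof}
The rank of $F$ is at most $N$, so we may assume $k\le N$. Put $\ell=N/k\ge1$.
Moving from left to right, close an interval as soon as its mean number of particles reaches $\ell$.
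This cuts $[1,L]$ into at most $k+1$ intervals $J$, each with $N_J\le2\ell$.
For $s=0,1,\dots$, let $\mathcal J_s$ be the class of those intervals for which $2^s\le1+d_J<2^{s+1}$.

Fix $J\in\mathcal J_s$. Let $J_1$ and $J_2$ be the nearest members of $\mathcal J_s$ to the left and to the right of $J$.
Let $\widehat J$ be the complement of $J_1^-\cup J_2^+$. If $J_1$ or $J_2$ does not exist, the corresponding set and the corresponding terms below are omitted.
Any $h\in\bbc^L$ splits as $\one_{\widehat J}h+\one_{J_1^-}h+\one_{J_2^+}h$.
Apply (\ref{FP}) to the last two parts. The complement of $J_1^+$ lies to the left of $J$, and the complement of $J_2^-$ lies to its right.
So (\ref{support}) gives
\[
\one_JFh=\one_JF\,\one_{\widehat J}h
+\one_J(F-\wt F)\,\one_{J_1^+}P\one_{J_1^-}h
+\one_J(F+\wt F)\,\one_{J_2^-}P\one_{J_2^+}h .
\]

Let $h_1,\dots,h_k$ be orthonormal. By Lemma \ref{damp} and the definition of $d_{J_1}$ and $d_{J_2}$,
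\[
\sum_i\|\one_JFh_i\|^2\le\frac{C\sqrt\ell}{1+d_J}\Big(\sum_i\|\one_{\widehat J}h_i\|^2+d_{J_1}+d_{J_2}\Big)
\le C\sqrt\ell\,\Big(2^{-s}\sum_i\|\one_{\widehat J}h_i\|^2+4\Big).
\]
For fixed $s$, each site belongs to at most three of the sets $\widehat J$, $J\in\mathcal J_s$. Summing over $J$ and $s$, we obtain
\[
\sum_i\|Fh_i\|^2\le C\sqrt\ell\,\big(6k+4(k+1)\big)\le C_0\sqrt{Nk}.\qedhere
\]
\end{proof}

\subsection{The case of a finite chain}
We prove (\ref{mainbound}) for $\rho_I$. If $N_I\le k$, then $S_k(\rho_I)\le N_I\le\sqrt{N_Ik}$.
Otherwise put $\ell=N_I/k>1$ and $q=\lceil\log_2k\rceil$. Cut $I$ as in (\ref{split}), cut each part again, and continue for $q$ generations.
Say that the final intervals have height $0$, their parents height $1$, and so on.
An interval $J$ of height $0$ has $N_J\le1+2^{-q}N_I\le2\ell$.

We claim that every interval $J$ of height $t$ satisfies
\begin{equation}\label{ind}
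S_j(\rho_J)\le B_t\big(j\sqrt\ell+N_J/\sqrt\ell\,\big)\qquad\text{for all }j\ge0,
\end{equation}
where $B_0=100\sqrt2$ and $B_{t+1}=B_t+\sqrt{C_0B_t}$. For $t=0$ this follows from Proposition \ref{top}.

Let $J=J_1\cup J_2$ have height $t+1$, and write $\Theta=j\sqrt\ell+N_J/\sqrt\ell$. By (\ref{ind}) for the two parts,
\[
S_j(\rho_{J_1}\oplus\rho_{J_2})=\max_{j_1+j_2=j}\big(S_{j_1}(\rho_{J_1})+S_{j_2}(\rho_{J_2})\big)\le B_t\Theta .
\]
The positive eigenvalues of $\rho_J-\rho_{J_1}\oplus\rho_{J_2}$ are the nonzero singular values of $\one_{J_2}\rho\one_{J_1}$.
By Lemma \ref{corner} and Proposition \ref{KF}, the sum of the $j$ largest of them is at most
\[
\big(C_0\sqrt{jN_J}\cdot B_t\Theta\big)^{1/2}\le\sqrt{C_0B_t}\;\Theta .
\]
Subadditivity of $S_j$ now gives (\ref{ind}) at height $t+1$.

Since $\sqrt{B_{t+1}}\le\sqrt{B_t}+\frac12\sqrt{C_0}$, we have $B_q\le C(q+1)^2$. Taking $J=I$ and $j=k$ in (\ref{ind}), we get
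\[
S_k(\rho_I)\le2B_q\sqrt{N_Ik}\le C\sqrt{N_Ik}\,\ln^2(k+1).
\]

\subsection{Extension to the line and to mixtures}\label{sec-line}
Suppose first that the $\psi_i$ are step functions on finitely many consecutive cells of $\mathbb R$,
and that each cell lies either inside or outside $I$.
The determinant in (\ref{Psi}) vanishes when two variables lie in the same cell. Hence $\Psi$ is constant on every product of cells.
In the basis of normalized indicator functions of the cells, $\rho$ is exactly the density matrix of a Slater vector on a finite chain,
and it vanishes on the orthogonal complement. The bounds proved above therefore apply.

General orthonormal functions are $L^2$ limits of such orthonormal step functions. On $\mathbb Z$ they are limits of finitely supported ones.
Along the approximation, $\Psi$ converges in $L^2$, so $\rho_I$ converges in trace norm, and the bounds persist.

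For a mixture, $\rho_I$ and $N_I$ are averages of the corresponding quantities for pure states.
The bounds persist again, because $S_k$ is convex and the square root is concave.
Finally, $\lambda_k\le S_k(\rho)/k$, and $\sum_kk^{-p/2}\ln^{2p}(k+1)$ converges for $p>2$. This gives (\ref{Schatten}) and completes the proof
of Theorem \ref{main}.\qed

\section{Toeplitz determinants. Proof of Theorem \ref{Toep}}\label{sec-Toep}

Let $A$ be an $L\times L$ Hermitian contraction, and let $\rho$ be the density matrix from Lemma \ref{minors}.
Its mean number of particles is at most $L$. By Theorem \ref{main},
\begin{equation}\label{HS}
\sum_{x<y}\big|\det A_{[x+1,y],[x,y-1]}\big|^2\le2\tr\rho^2
\le CL\sum_{k=1}^L\frac{\ln^4(k+1)}k\le CL\ln^5(L+1).
\end{equation}

\subsection{Real symbols}
For real $f$ with $|f|\le1$, the matrix $A=(f_{j-k})$ is a Hermitian contraction. Put
$d_0=1+f_0$, $d_n=D_n(zf)$, and $d_{-n}=\overline{d_n}$ for $n\ge1$. Then
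\[
\det A_{[x+1,x+n],[x,x+n-1]}=D_n(z^{-1}f)=d_{-n},
\]
so that $2\rho(x,y)=d_{x-y}$. In a matrix of size $2L$, each difference $n\le L$ occurs at least $L$ times.
Thus (\ref{HS}) gives (\ref{T2}).

Since $\rho\ge0$ for every $L$, Herglotz's theorem provides a positive measure $\sigma$ with $d_n=\int e^{-in\theta}d\sigma(\theta)$.
Apply the bound $\|\rho\|\le100\sqrt L$ to the vector $\varphi(y)=e^{-iy\theta_0}$. We get
\[
\int\Big|\sum_{y=1}^Le^{iy(\theta-\theta_0)}\Big|^2d\sigma(\theta)\le200L^{3/2}.
\]
For $|\theta-\theta_0|\le1/L$ the integrand is at least $L^2/4$. Hence this arc has measure at most $800L^{-1/2}$.
As $\theta_0$ and $L$ are arbitrary, $\sigma(I)\le C|I|^{1/2}$ for every arc $I$.

\subsection{Complex symbols}
Let $T$ be any $L\times L$ contraction. Define a $2L\times2L$ matrix $A$ by
\[
A_{2j,2k-1}=T_{jk},\qquad A_{2k-1,2j}=\overline{T_{jk}},\qquad 1\le j,k\le L,
\]
with all other entries zero. It is a Hermitian contraction.
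For $I=[a,b]\subset[1,L-1]$, take $x=2a-1$ and $y=2b+1$. Sorting the rows and columns of $A_{[x+1,y],[x,y-1]}$ by parity leaves
the two square blocks $T_{I,I}$ and $(T_{I,I+1})^*$. Therefore
\[
\big|\det A_{[x+1,y],[x,y-1]}\big|=\big|\det T_{I,I}\,\det T_{I,I+1}\big|,
\]
and (\ref{HS}) gives (\ref{orderdisorder}).

Now let $T=(f_{j-k})$ have size $2L$. If $|I|=n$, then $\det T_{I,I}=D_n(f)$ and $\det T_{I,I+1}=D_n(zf)$.
Each length $n\le L$ occurs for at least $L$ intervals, and (\ref{T1}) follows.\qed

\end{document}
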